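\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\sK}{{\mathsf{K}}}
\newcommand{\wti}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PW}{PW}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Christoffel-Darboux Kernels of Arbitrary Measures]{Stability and Universality of Christoffel-Darboux Kernels of Arbitrary Measures}
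\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two measures agree on an interval, then their Christoffel-Darboux projections are locally ordered there, up to polylogarithmic errors. No regularity or absolute continuity is assumed. It follows that the kernel is determined, in trace norm, by the measure near the point and the distribution of the nearby zeros. We also identify the limits of the kernel on the scale $1/n$, at a typical point, for an arbitrary sequence of measures: every nonzero limit is the projection onto a Paley-Wiener space in $L^2$ of the tangent measure. For a class of measures that includes all doubling measures, the exponential type is given by the density of states.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}

Let $\mu$ be a positive measure on $\bbR$ with finite moments and infinite support. We call such a measure \emph{admissible}. Write $\{p_j\}_{j=0}^\infty$ for its orthonormal polynomials and $\cP_n$ for the polynomials of degree less than $n$. The orthogonal projection of $L^2(d\mu)$ onto $\cP_n$ is given by the Christoffel-Darboux (CD) kernel
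\begin{equation}
K_n(\mu;s,t)=\sum_{j=0}^{n-1}p_j(s)p_j(t).
\end{equation}
This kernel controls the spacing of the zeros of $p_n$. It is also the correlation kernel of the \emph{orthogonal polynomial ensemble}, the probability measure on $\bbR^n$ proportional to $\prod_{i<j}(t_i-t_j)^2\prod_j d\mu(t_j)$. When $\mu$ has a positive weight $w$ near $x$ and satisfies suitable further conditions, one has \emph{bulk universality}:
\begin{equation}\label{eq:sine}
\frac1n K_n\Big(\mu;x+\frac an,x+\frac bn\Big)\longrightarrow\frac{\sin(\pi\rho(x)(b-a))}{\pi w(x)(b-a)},
\end{equation}
where $\rho$ is the density of zeros (see, e.g., \cite{als,lub1,totik}). The limit sees nothing of $\mu$ except its behavior near $x$ and the number $\rho(x)$.

Breuer, Last and Simon \cite{bls} showed that a limit of the form \eqref{eq:sine} survives a change of boundary condition and, almost everywhere, a summable perturbation of the diagonal Jacobi parameters. They work at Lebesgue points of a positive weight, leave singular measures aside, and ask how the asymptotics of $K_n$ near $x$ are tied to the behavior of $\mu$ near $x$. For the sine kernel this is now understood. Eichinger, Luki\'c and Simanek \cite{els} found a purely local sufficient condition, and Eichinger, Luki\'c and Woracek \cite{elw} characterized the regularly varying scaling limits at $x$ by the uniqueness of the tangent measure of $\mu$ at $x$. Some singular measures have sine kernel limits \cite{breuer,elw}, but the standard ones have many tangent measures at a typical point. Their fine structure is a known open problem; see the introduction of \cite{ekly}, where limit cycles of kernels are found at the eventually periodic points of certain self-similar measures.

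Our aim is to show that the locality expressed by \eqref{eq:sine} is a property of \emph{all} measures. We first compare two kernels at finite degree, and then identify the scaling limits.

Let $N\geq3$, let $1\le n,m\leq N$, and let $\mu,\wti\mu$ be admissible measures with
\begin{equation}\label{eq:hyp}
d\wti\mu=e^{-2V}d\mu\quad\text{on }(-2,2),
\end{equation}
where $V$ is analytic in $\{|z|<2\}$, real on $(-2,2)$, and $|V|\leq N$. The case $V=0$ is already of interest. The two measures are unrelated outside $(-2,2)$. For an interval $J\subset(-2,2)$, let $D_J$ be the self-adjoint operator on $L^2(J,d\mu)$ with kernel
\begin{equation}
D(s,t)=K_n(\mu;s,t)-e^{-V(s)}K_m(\wti\mu;s,t)e^{-V(t)}.
\end{equation}
We write $(D_J)_\pm\geq0$ for its positive and negative parts and $\|\cdot\|_1$ for the trace norm. If $\mu=\wti\mu$ and $V=0$, one of $(D_J)_\pm$ vanishes, since $\cP_n$ and $\cP_m$ are nested. Our first result, proved in Section 3, says that this is always nearly so.

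\begin{theorem}\label{thm:order}
There is an absolute constant $C$ with the following property. Assume \eqref{eq:hyp} and let $T\geq\log N$. Then $[-1,1]$ can be partitioned into at most $C\log^4(2+N/T)$ intervals $J$, each satisfying
\begin{equation}\label{eq:order}
\min\big\{\Tr(D_J)_+,\ \Tr(D_J)_-\big\}\leq CT.
\end{equation}
\end{theorem}

\begin{remark}
This is a local, quantitative form of de Branges' ordering theorem \cite[Theorem 35]{db}, which concerns two spaces embedded in the same $L^2(d\mu)$. The functions $U_1,U_2$ in our proof are adapted from his. His proof ends by showing that one of two entire functions vanishes. That step is unavailable locally, and we replace it by a count of the places where both functions are large (Lemma \ref{lem:count}).
\end{remark}

The trace norm of a semidefinite operator is the modulus of its trace, and $\Tr D_J$ is essentially a difference of numbers of zeros. This leads to a stability theorem. Let $Z$ and $\wti Z$ be the counting measures of the zeros of $p_n(\mu;\cdot)$ and $p_m(\wti\mu;\cdot)$, and put
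\begin{equation}
\Delta=\sup\big\{|Z(J)-\wti Z(J)|:\ J\subset(-2,2)\text{ an interval}\big\}.
\end{equation}

\begin{theorem}\label{thm:stab}
Assume \eqref{eq:hyp} and let $T=\Delta+\log N$. Then, with an absolute constant $C$,
\begin{equation}\label{eq:stab}
\|D_{[-1,1]}\|_1\leq CT\log^4(2+N/T).
\end{equation}
In particular, the right side bounds both
\[
\int_{[-1,1]}|D(t,t)|\,d\mu(t)\qquad\text{and}\qquad\iint_{[-1,1]^2}|D(s,t)|^2\,d\mu(s)d\mu(t).
\]
\end{theorem}

\begin{corollary}\label{cor:coupling}
In the setting of Theorem \ref{thm:stab}, the orthogonal polynomial ensembles of $(\mu,n)$ and $(\wti\mu,m)$ can be coupled so that the expected number of points of $[-1,1]$ which belong to exactly one of them is at most $CT\log^4(2+N/T)$.
\end{corollary}

\begin{remark}
Each kernel by itself can have trace norm of order $N$, and \eqref{eq:stab} is $o(N)$ as soon as $\Delta=o(N)$. Thus macroscopic agreement of the zeros forces microscopic agreement of the kernels. The bound is sharp apart from the logarithms: if $V=0$ and $\wti\mu=\mu$ is supported in $[-1,1]$, then $\|D_{[-1,1]}\|_1=|n-m|=\Delta$. We do not claim that the exponent $4$ is optimal. By an affine change of variable, both theorems hold with the same constants on intervals of any length.
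\end{remark}

\begin{remark}
The closest earlier result is Lubinsky's localization principle \cite{lub1}, extended to general sets by Totik \cite{totik}. It starts from ordered measures, $\mu\leq\wti\mu$, and uses Stahl-Totik regularity and conditions on the weight to compare Christoffel functions. Stability in an averaged sense under multiplication by a fixed continuous function is studied in \cite{bd,finski}. Theorem \ref{thm:stab} needs neither regularity nor a weight. It allows Cantor supports, exponentially large perturbations, and measures that depend on $n$.
\end{remark}

We turn to scaling limits. Let $\{\mu_n\}$ be any sequence of admissible measures, let $I$ be a bounded open interval, and let $c_n:I\to(0,\infty)$ be Borel functions. Define
\begin{equation}
\nu_{n,x}(E)=\frac{\mu_n(x+E/n)}{c_n(x)},\qquad
\cK_{n,x}(a,b)=c_n(x)K_n\Big(\mu_n;x+\frac an,x+\frac bn\Big),
\end{equation}
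so that $\cK_{n,x}$ is the $n$th CD kernel of $\nu_{n,x}$. For a singular measure one does not expect $\nu_{n,x}$ to converge at a fixed $x$. As in the theory of fractal sceneries \cite{hochman}, we choose $x$ uniformly in $I$ and ask for convergence in distribution, denoted by $\Rightarrow$. Measures carry the vague topology and kernels the topology of locally uniform convergence on $\bbC^2$. The index $n$ may always be restricted to a subsequence.

\begin{definition}
Let $\nu$ be a locally finite measure on $\bbR$, let $\rho>0$ and let $\tau\in\bbR$. The \emph{Paley-Wiener space} $\PW(\nu;\rho,\tau)$ consists of the entire functions $f$ with $\int|f|^2d\nu<\infty$ and
\[
\log|f(z)|\leq\pi\rho|\Ima z|+\tau\Rea z+o(|z|),\qquad |z|\to\infty.
\]
\end{definition}

We say that $\nu$ is \emph{nondiscrete} if $\supp\nu$ has a finite accumulation point. The next theorem is proved in Section 4.

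\begin{theorem}\label{thm:limits}
\emph{(i)} Suppose $(\nu_{n,x},\cK_{n,x})\Rightarrow(\nu,\cK)$. Then, almost surely, either $\cK(t,t)d\nu(t)$ is the zero measure, or the limit
\begin{equation}\label{eq:rho}
\rho=\lim_{R\to\infty}\frac1{2R}\int_{-R}^R\cK(t,t)\,d\nu(t)
\end{equation}
exists in $(0,\infty)$ and, for some $\tau\in\bbR$, $\cK$ is the kernel of the orthogonal projection of $L^2(d\nu)$ onto $\PW(\nu;\rho,\tau)$.

In the second case, $\tau=0$ if $\nu([-R,R])$ grows at most polynomially, and $\cK(z,\overline\zeta)$ is the reproducing kernel of $\PW(\nu;\rho,\tau)$ if $\nu$ is nondiscrete.

\emph{(ii)} If $\nu_{n,x}\Rightarrow\nu$ and $\nu$ is almost surely nondiscrete, then the random kernels $\cK_{n,x}$ are tight.
\end{theorem}

\begin{remark}
Lebesgue measure gives the sine kernel. For this case, theorems on universality in measure are due to Lubinsky \cite{lub3} and Levin-Lubinsky \cite{ll}. That limits of CD kernels lead to de Branges spaces was observed by Lubinsky \cite{lub2}, and \cite{elw} relates chains of such spaces to tangent measures of polynomial growth. What remains is to decide which space occurs. In general a chain is not parametrized by exponential type \cite{bb,ekly}. Theorem \ref{thm:limits} shows that at typical points the growth does single out the space, with no condition on $\nu$.
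\end{remark}

In Theorem \ref{thm:limits}, $\rho$ is a microscopic density and may be random. Under a weak doubling condition it equals the density of states.

\begin{definition}\label{def:tempered}
The sequence $\{\mu_n\}$ is \emph{tempered} on $I$ if the $\mu_n$ are supported in a common compact set and, for some $\gamma>0$, the functions
\[
\Theta_n(x)=\sup_{s\geq1}\frac{\mu_n([x-s/n,x+s/n])}{s^\gamma\,\mu_n([x-1/n,x+1/n])}
\]
satisfy $\lim_{\lambda\to\infty}\limsup_{n\to\infty}|\{x\in I:\Theta_n(x)>\lambda\}|=0$. Here $\Theta_n=\infty$ where the denominator vanishes. A measure $\mu$ is tempered if the constant sequence $\mu_n=\mu$, $n=1,2,\dots$, is.
\end{definition}

Every compactly supported measure that is doubling on $I$ is tempered there. So is every compactly supported measure with $w>0$ a.e.\ on $I$, whatever its singular part. For tempered sequences we take $c_n(x)=\mu_n([x-1/n,x+1/n])$, or $1$ where this vanishes. The $\nu_{n,x}$ are then tight. Let $Z_n$ count the zeros of $p_n(\mu_n;\cdot)$. In Section 5 we prove

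\begin{theorem}\label{thm:tempered}
Let $\{\mu_n\}$ be tempered on $I$. Consider any subsequence along which $Z_n/n\to\kappa$ weakly and $(x,\nu_{n,x})\Rightarrow(x,\nu)$. Unless $\mu_n$ is a fixed tempered measure, assume that $\nu$ is almost surely nondiscrete. Then $\kappa$ has a positive real analytic density $\rho_\kappa$ on $I$, and
\begin{equation}\label{eq:univ}
(x,\nu_{n,x},\cK_{n,x})\Rightarrow\big(x,\nu,\cK^{\nu,\rho_\kappa(x)}\big),
\end{equation}
where $\cK^{\nu,\rho}(z,\overline\zeta)$ is the reproducing kernel of $\PW(\nu;\rho,0)$. If the $\mu_n$ are supported in $\overline I$, then $\kappa$ is the arcsine distribution on $I$.
\end{theorem}

\begin{remark}
If $\xi$ is a zero of $p_n$, the other zeros are those of $K_n(\mu_n;\xi,\cdot)$. Zeros can be divided out in $\PW(\nu;\rho,0)$, so $\cK^{\nu,\rho}(\xi,\cdot)$ never vanishes identically. By Hurwitz's theorem, any joint limit of the rescaled zeros therefore consists of any one of its points, $\xi$, and the zeros of $\cK^{\nu,\rho_\kappa(x)}(\xi,\cdot)$. This is what replaces clock spacing for singular measures.
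\end{remark}

\begin{remark}
For a purely singular example, let $\mu$ be the law of $\sum_{j\geq1}\epsilon_j2^{-j}$, where the digits are independent and equal $1$ with probability $p\in(0,\frac12)$. Let $2^{-k}\leq1/n<2^{1-k}$ and let $l$ be a positive integer. Outside a set of $x$ of measure at most $2^{2-l}$, each set $[x-2^{j-k},x+2^{j-k}]\cap[0,1]$, $j\geq0$, lies in one dyadic interval of generation $(k-2j-l)_+$. Its mass is then at most $p^{-2j-l}c_n(x)$, so $\mu$ is tempered on $(0,1)$.

Along $n=2^k$, the measures $\nu_{n,x}$ converge in distribution. The limit $\nu$ places on $[j-u,j+1-u]$, $j\in\mathbb Z$, a translate of $\mu$ with mass proportional to $(p/(1-p))^{s_j}$. Here $u$ is uniform in $[0,1]$, $s_j$ is the change in the digit sum when $j$ is added to a Haar random $2$-adic integer, and these and $x$ are independent. Thus \eqref{eq:univ} holds with this $\nu$ and $\rho_\kappa(x)=1/(\pi\sqrt{x(1-x)})$.
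\end{remark}

\begin{remark}
Our results hold in the mean or at typical points, and make no assertion at a prescribed point. Theorems \ref{thm:limits} and \ref{thm:tempered} concern the scale $1/n$. When the density of states is singular, as for the Cantor measure, only Theorems \ref{thm:order} and \ref{thm:stab} give information.
\end{remark}

Section 2 collects facts about a single measure, including an approximation lemma on which all the theorems rest. Section 3 proves Theorems \ref{thm:order} and \ref{thm:stab} and Corollary \ref{cor:coupling}. Sections 4 and 5 prove Theorems \ref{thm:limits} and \ref{thm:tempered}.

\section{Preliminaries}

Throughout, $y=\Ima z$, and $B(a,r)$ is the closed disk with center $a$ and radius $r$. For an interval $J$, $\lambda J$ is the concentric closed interval of length $\lambda|J|$.

Fix an admissible $\mu$ and $n\geq1$. Let $P$ be the projection onto $\cP_n$, let $P^\perp=1-P$, let $Z$ count the zeros of $p_n$, and put
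\begin{equation}\label{eq:notation}
k(z)=K_n(\mu;z,\overline z)^{1/2},\qquad d\sigma(t)=k(t)^2d\mu(t),\qquad F(z)=\int\frac{dZ(t)}{t-z}.
\end{equation}
Thus $F=-p_n'/p_n$, $\sigma(\bbR)=n$, and $k(z)$ is the maximum of $|g(z)|$ over unit vectors $g\in\cP_n$. We use the CD formula
\begin{equation}\label{eq:CD}
(s-t)K_n(\mu;s,t)=a_n\big(p_n(s)p_{n-1}(t)-p_{n-1}(s)p_n(t)\big),\qquad a_n>0.
\end{equation}

The first lemma is elementary. Part (c) is a version of the comparison of $\sigma$ with $Z$ in \cite{simon}, and (d) is the usual displacement rank argument (cf.\ \cite{bt}).

\begin{lemma}\label{lem:basic}
\emph{(a)} $\log k$ is subharmonic, $k(x+iy)$ is even in $y$ and nondecreasing in $|y|$, and
\[
|\log k(z)-\log k(i)|\leq n\log\big((2+|z|)^2/|y|\big).
\]
\emph{(b)} For $y>0$, $\ |\partial_z\log k(z)^2+F(z)|\leq1/y$.

\noindent\emph{(c)} For $\chi\in C_c^\infty(\bbR)$ there is a constant $C_\chi$, depending only on $\chi$, such that for all $a\in\bbR$ and $r>0$,
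\[
\Big|\int\chi\Big(\frac{t-a}r\Big)\,d(\sigma-Z)(t)\Big|\leq C_\chi .
\]
\emph{(d)} For every bounded interval $J$ of positive length, $\|1_JP1_{\bbR\setminus2J}\|_1\leq4$.
\end{lemma}

\begin{proof}
(a) We have $k^2=\sum_{j<n}|p_j|^2$, and each $p_j$ has only real zeros. For real $\xi$, both $|z-\xi|/|i-\xi|$ and its reciprocal are at most $(2+|z|)^2/|y|$.

(b) By \eqref{eq:CD}, $k^2=|p_n|^2h/y$, where $h=\Ima(-a_np_{n-1}/p_n)$ is positive and harmonic in the upper half-plane $\bbC_+$. Harnack's inequality gives $|\partial_z\log h|\leq1/(2y)$, and $|\partial_z\log y|=1/(2y)$.

(c) Let $X$ be multiplication by $t$. The operators $P(X-z)^{-1}P$ and $(PXP-z)^{-1}$ on $\cP_n$ agree on $(t-z)\cP_{n-1}$. Their difference therefore has rank at most one and norm at most $2/|y|$. Taking its trace gives $|\int(t-z)^{-1}d(\sigma-Z)|\leq2/|y|$. By an affine change of $\mu$ we may assume $a=0$ and $r=1$. Now write $\chi(t)=\pi^{-1}\int\overline\partial\wti\chi(z)(t-z)^{-1}dA(z)$, where $dA$ is area and $\wti\chi$ is a compactly supported extension of $\chi$ with $|\overline\partial\wti\chi|\leq C|y|$.

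(d) We may assume $2J=[-2,2]$. On $J\times(\bbR\setminus2J)$, for $d\geq0$,
\[
K_n(\mu;s,t)=(s/t)^dK_n(\mu;s,t)+(t-s)K_n(\mu;s,t)\sum_{j<d}s^jt^{-j-1}.
\]
The first kernel has norm at most $2^{-d}$, and by \eqref{eq:CD} the second has rank at most $2d$. So the $(2d+1)$th singular value is at most $2^{-d}$.
\end{proof}

We next give a local criterion for an analytic function to be close to $\cP_n$. For nonreal $z$ let $e_z=P^\perp(t-z)^{-1}$. If $g\in\cP_n$, then $(g(t)-g(z))/(t-z)\in\cP_n$, so $g(z)e_z=P^\perp\big(g/(t-z)\big)$. Maximizing over $g$ gives $\|e_z\|\leq1/(|y|k(z))$.

Let $\cD$ be an open disk centered on $\bbR$, let $E=\cD\cap\bbR$, and let $f$ be analytic in $\cD$ with $f1_E\in L^2(d\mu)$. Define
\begin{equation}\label{eq:Phi}
\Phi_f(z)=P^\perp\Big(\frac{f(t)1_E(t)-f(z)}{t-z}\Big),\qquad z\in\cD.
\end{equation}
For each real $t$ the quotient is analytic in $z\in\cD$. For $z$ in a compact subset of $\cD$ it is bounded by a constant times $1+|f(t)|1_E(t)$. Hence $\Phi_f$ is an analytic $L^2(d\mu)$-valued function on all of $\cD$. Off the real axis,
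\begin{equation}\label{eq:Phibound}
\Phi_f(z)=P^\perp\frac{f1_E}{t-z}-f(z)e_z,\qquad
\|\Phi_f(z)\|\leq\frac1{|y|}\Big(\|f1_E\|+\frac{|f(z)|}{k(z)}\Big).
\end{equation}

For $a\in\bbR$, $r>0$ and an integer $d\geq1$, put
\[
\phi(z)=\frac{1-u^{2d}}{1+(2u)^{2d}},\quad u=\frac{z-a}r,\qquad\qquad\phi_0=\phi\,1_{[a-r,a+r]}.
\]
The function $\phi$ has $2d$ simple nonreal poles, all on $|z-a|=r/2$. Let $\Xi(a,r,d)$ be the set of poles and $b_\zeta$ the residue at $\zeta$. On $\bbR$ we have
\begin{equation}\label{eq:filter}
0\leq\phi_0\leq1,\qquad\text{and}\qquad 1-\phi_0(t)\leq2\cdot4^{-d}\leq2^{-d}\quad\text{if }|t-a|\leq r/4.
\end{equation}

\begin{lemma}\label{lem:approx}
If $B(a,r)\subset\cD$, then
\[
\Big\|P^\perp(\phi_0f)-\sum_{\zeta\in\Xi(a,r,d)}b_\zeta f(\zeta)e_\zeta\Big\|
\leq2^{1-d}\Big(\|f1_E\|+r\max_{B(a,r)}\|\Phi_f\|\Big).
\]
\end{lemma}

\begin{proof}
For $u=e^{i\theta}$ we have $|1-u^{2d}|\leq2d|\sin\theta|$ and $|1+(2u)^{2d}|\geq\frac344^d$. Since $d\leq2^{d-1}$,
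\begin{equation}\label{eq:circle}
|\phi(z)|\leq2^{1-d}|y|/r\qquad\text{for }|z-a|=r.
\end{equation}
By the residue theorem, for every real $t$,
\[
\phi_0(t)f(t)-\sum_\zeta\frac{b_\zeta f(\zeta)}{t-\zeta}=-\frac1{2\pi i}\oint_{|z-a|=r}\frac{\phi(z)f(z)}{t-z}\,dz.
\]
This includes $t=a\pm r$, where $\phi$ vanishes. By \eqref{eq:circle}, the integral converges absolutely in $L^2(d\mu)$. Apply $P^\perp$, and use \eqref{eq:circle} together with the bound $\|f(z)e_z\|\leq\|f1_E\|/|y|+\|\Phi_f(z)\|$, which follows from \eqref{eq:Phibound}.
\end{proof}

Finally, we quote two facts from potential theory.

\smallskip
\noindent\emph{Beurling's estimate} (a consequence of the projection theorem, \cite[Section III.9]{gm}). There is an absolute $c_0\in(0,1)$ such that, if a curve joins the circles $|\zeta-z|=3r/2$ and $|\zeta-z|=2r$, then Brownian motion started at $z$ hits the curve before the outer circle with probability at least $c_0$.

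\smallskip
\noindent\emph{Compactness} (a consequence of \cite[Theorem 4.1.9]{hormander}). If subharmonic functions on $\bbC$ are locally uniformly bounded above and converge almost everywhere to a finite limit, then they converge in $L^1_{\rm loc}$.

\section{Proofs of Theorems \ref{thm:order} and \ref{thm:stab}}

In this section $C$ denotes absolute constants. A function $v$ is \emph{symmetric} if $v(\overline z)=v(z)$. Given two functions $v_1,v_2$, we call a closed disk \emph{mixed} if each $v_j$ takes a value $\geq1$ on it. We begin with a relative of the Denjoy-Carleman-Ahlfors theorem.

\begin{lemma}\label{lem:count}
Let $v_1,v_2$ be continuous, symmetric and subharmonic near $B(0,6)$, with $0\leq v_j\leq M$ and $v_1v_2=0$, where $M\geq3$. Let $B_l=B(x_l,r)$, $1\leq l\leq p$, be mixed disks whose centers lie in $[-1,1]$ and are at least $7r$ apart. Then $p\leq C\log^3M$.
\end{lemma}

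\begin{proof}
Let $L$ be the least integer with $2(1-c_0)^L<1/M$, so that $1\leq L\leq C\log M$. Put $\delta=1/(4L)$. If $r>\delta/10$, then $p\leq1+2/(7r)\leq CL$. So assume $r\leq\delta/10$.

The open sets $\Omega_j=\{|z|<6:v_j(z)>0\}$ are disjoint. By the maximum principle, each of their components reaches the circle $|z|=6$. Suppose $|z|\leq2$ and $z$ is within distance $s\leq1/4$ of $\Omega_j$. By Beurling's estimate, Brownian motion from $z$ hits $\Omega_j$ before moving distance $2s$ with probability at least $c_0$.

Fix $l$, start Brownian motion at a point of $B_l$ where $v_1\geq1$, and stop it on $|z|=5$. Say that it \emph{survives} if the whole path lies in $\Omega_1$. Along the path $v_1$ is a bounded submartingale, so by optional stopping the survival probability is at least $1/M$. By the strong Markov property, each of the following events has probability at most $(1-c_0)^L$.

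\begin{enumerate}
\item[(1)] The path survives and meets more than $L$ of the disks. Indeed, at the start, and whenever it first meets a new disk, it is within $2r$ of $\Omega_2$. It must then move at least $5r$ to reach another disk.
\item[(2)] The path survives, and each of its first $L$ successive displacements of size $2\delta$ begins within distance $\delta$ of $\Omega_2$. These displacements take place in $B(0,2)$.
\end{enumerate}

So some surviving path belongs to neither event. An initial part of it is a path $\gamma_l^1\subset\Omega_1\cap B(0,2)$ which meets at most $L$ disks and joins $B_l$ to a point $\zeta_l$ at distance greater than $\delta$ from $\Omega_2$. Exchanging $v_1$ and $v_2$ and using only (1), we get a path $\gamma_l^2\subset\Omega_2$ which meets at most $L$ disks and joins $B_l$ to $|z|=5$. The map $x+iy\mapsto x+i|y|$ preserves all these properties, so we may take the paths in the closed upper half-plane.

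Cover the upper half of $B(0,2)$ by $CL^2$ closed squares of diameter $\delta/2$ lying in the closed upper half-plane. One of them, $S$, contains $\zeta_l$ for $p'\geq p/(CL^2)$ indices $l$. Its distance from $\Omega_2$ exceeds $\delta/2$. Each disk meets $\Omega_2$ and has diameter at most $\delta/5$, so $S$ meets no disk.

Join two of these $p'$ indices by an edge if a path belonging to one meets the disk of the other. This graph has at most $2Lp'$ edges, so by Tur\'an's theorem it has an independent set of size at least $p'/(4L+1)$. We claim that it has no independent set of size three. This gives $p\leq CL^3$, as required.

Suppose three indices are independent. Delete from each of their six paths the part before its last visit to its own disk. Define three sets:
\begin{itemize}
\item $H_1$ is the union of $S$ and the three paths $\gamma_l^1$;
\item $H_2$ is the union of the upper half of $\{|z|=5\}$ and the three paths $\gamma_l^2$;
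\item $H_3$ is the union of the three segments from $x_l-ir$ to $-i$.
\end{itemize}
These sets are pairwise disjoint. Each meets each of the three disks in exactly one boundary point, and stays path connected when these points are removed. So each $H_j$ contains three arcs which join a common point to the three disks and are otherwise disjoint. Continuing the arcs along radii to the centers, we obtain a planar embedding of the complete bipartite graph $K_{3,3}$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
We shall construct a partition for which $4J\subset(-2,2)$ and
\begin{equation}\label{eq:order4}
\min\big\{\Tr(D_{4J})_+,\ \Tr(D_{4J})_-\big\}\leq CT.
\end{equation}
This implies \eqref{eq:order}, because $\Tr(Y^*DY)_\pm\leq\Tr D_\pm$ for any contraction $Y$.

Cut $[-1,1]$ into $200$ equal intervals and rescale each of them to $[-1,1]$. We may thus assume that the hypotheses on $V$, and \eqref{eq:hyp}, hold in $\cD=\{|z|<200\}$ and on its real diameter. Objects of Section 2 that belong to $(\wti\mu,m)$ carry a tilde. For $z\in\cD$ define
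\begin{align*}
U_1(z)&=\log^+\sup\big\{\|\wti\Phi_{e^Vf}(z)\|:\ f\in\cP_n,\ \|f\|_{L^2(d\mu)}\leq1\big\},\\
U_2(z)&=\log^+\sup\big\{\|\Phi_{e^{-V}f}(z)\|:\ f\in\cP_m,\ \|f\|_{L^2(d\wti\mu)}\leq1\big\}.
\end{align*}
Each supremum is the norm of an analytic operator-valued function, so $U_1$ and $U_2$ are continuous and subharmonic. Conjugating the coefficients of $f$ shows that they are symmetric. For an interval $J\subset[-1,1]$, let $B_J$ be the concentric closed disk of radius $8|J|\leq16$.

\smallskip
\noindent\emph{Step 1. If $U_1\leq T'$ on $B_J$, then $\Tr(D_{4J})_+\leq C(1+T')$. If $U_2\leq T'$ on $B_J$, then $\Tr(D_{4J})_-\leq C(1+T')$.}

The two statements are symmetric, so we prove the first. Let $d\geq1$ and let $\phi_0$ and $\Xi$ correspond to $B_J$ and $d$. Let $\psi\in L^2(4J,d\mu)$ be a unit vector such that $f=P\psi$ vanishes on $\Xi$. This imposes $2d$ linear conditions on $\psi$. The function $\wti\psi=e^V\psi$ is a unit vector in $L^2(d\wti\mu)$, and
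\[
\langle\psi,D_{4J}\psi\rangle=\|P\psi\|^2-\|\wti P\wti\psi\|^2 .
\]
Put $g=\phi_0e^Vf\in L^2(d\wti\mu)$ and $\eps=2^{1-d}(1+16e^{T'})$. Then $\|g\|\leq\|f\|$, and Lemma \ref{lem:approx} gives $\|\wti P^\perp g\|\leq\eps\|f\|$. By \eqref{eq:filter}, $1-\phi_0\leq\eps$ on $4J$. Hence
\[
\|f\|^2=\langle\psi,f\rangle_{\mu}\leq|\langle\wti\psi,g\rangle_{\wti\mu}|+\eps\|f\|\leq\big(\|\wti P\wti\psi\|+2\eps\big)\|f\|.
\]
So $\|P\psi\|\leq\|\wti P\wti\psi\|+2\eps$, and therefore $\langle\psi,D_{4J}\psi\rangle\leq4\eps$. By the min-max principle, at most $2d$ eigenvalues of $D_{4J}$ exceed $C2^{-d}e^{T'}$. None exceeds $1$, and summing over $d$ proves the claim.

\smallskip
\noindent\emph{Step 2. A priori bounds.}

Let $W=\Rea V+\log k-\log\wti k$. By \eqref{eq:Phibound},
\begin{equation}\label{eq:UW}
U_1\leq W_++\log^+(2/|y|),\qquad U_2\leq W_-+\log^+(2/|y|).
\end{equation}
By Lemma \ref{lem:basic}(a), $|W(z)-W(i)|\leq2N\log(C_0/|y|)$ in $\cD$, with $C_0=202^2e$. Put $\lambda=2+N/T$.

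If $W(i)\leq-2N\log(C_0\lambda)$, then $W_+\leq2N\log^+(1/(\lambda|y|))$. Averaging \eqref{eq:UW} over unit disks gives $U_1\leq C+CN/\lambda\leq CT$ on $B(0,100)$. By Step 1, the trivial partition then satisfies \eqref{eq:order4}. The same holds, using $U_2$, if $W(i)\geq2N\log(C_0\lambda)$.

In the remaining case, the same averaging gives $U_j\leq CN\log\lambda$ on $B(0,100)$. Hence
\begin{equation}\label{eq:M}
U_1,U_2\leq TM\quad\text{on }B(0,100),\qquad M=C\lambda^2\geq3 .
\end{equation}
Since $T\geq\log N$, we have $M\leq e^{CT}$.

\smallskip
\noindent\emph{Step 3. Separating the two functions.}

Put $r_0=(2M^2)^{-6}$. Choose an absolute constant $A$ so large that $s=2e^{-AT}$ satisfies $100s\leq r_0$. Let $u_j=(U_j/T-A)_+$. By \eqref{eq:UW}, $u_1u_2=0$ wherever $|y|\geq s$.

Fix $a\in[-50,50]$ and let $m_j(r)=\max_{B(a,r)}u_j$. If $100s\leq r\leq1$, the strip $|y|<s$ covers less than $0.02$ of the area of $B(a,r)$. So one of the sets $\{u_j>0\}$ covers at most $0.51$ of that area. For this $j$, the sub-mean value inequality on disks of radius $0.9r$ gives
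\[
m_j(r/10)\leq\tfrac{0.51}{0.81}\,m_j(r)\leq\tfrac23m_j(r).
\]
We iterate from $r=1$, using \eqref{eq:M} and $\log_{10}(3/2)>1/6$. This gives
\[
m_1(r_0)m_2(r_0)\leq\tfrac32M^2r_0^{1/6}<1 .
\]
Let $v_j=(u_j-1)_+$. We have shown that on each disk $B(a,r_0)$ one of $v_1,v_2$ vanishes identically. Since $s<r_0$, it follows that $v_1v_2=0$ on $B(0,50)$, so Lemma \ref{lem:count} applies to $v_1,v_2$. It also follows that no disk $B_J$ of radius at most $r_0$ is mixed.

\smallskip
\noindent\emph{Step 4. The partition.}

Starting with $[-1,1]$, bisect an interval $J$ whenever $B_J$ is mixed. By Step 3 this stops after at most $C\log M$ generations. The intervals of one generation fall into $56$ families, in each of which the centers are at least $56|J|$ apart. This is seven times the radius of $B_J$. By Lemma \ref{lem:count}, at most $C\log^3M$ intervals of each generation are bisected. The final partition therefore has at most $C\log^4M\leq C\log^4\lambda$ intervals. For each of them, one of $U_1,U_2$ is at most $(A+2)T$ on $B_J$, and Step 1 gives \eqref{eq:order4}.
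\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Take the partition just constructed and write $D_{[-1,1]}=\sum_J1_JD_{[-1,1]}$. Lemma \ref{lem:basic}(d), applied to both measures, gives
\[
\|1_JD_{[-1,1]}\|_1\leq\|D_{2J}\|_1+8.
\]
Let $\chi$ be a rescaled copy of a fixed smooth unimodal function, with $1_{2J}\leq\chi\leq1_{4J}$. Then $D_{2J}$ is a compression of $S=\chi^{1/2}D_{4J}\chi^{1/2}$. By \eqref{eq:order4},
\[
\|D_{2J}\|_1\leq\|S\|_1=|\Tr S|+2\min\{\Tr S_+,\Tr S_-\}\leq|\Tr S|+CT .
\]
Now $\Tr S=\int\chi\,d(\sigma-\wti\sigma)$. By Lemma \ref{lem:basic}(c), this is within $C$ of $\int\chi\,d(Z-\wti Z)$. The latter has modulus at most $\Delta$, because the sets $\{\chi>u\}$, $0<u<1$, are intervals. Summing over $J$ proves \eqref{eq:stab}.

The integral of $|D(t,t)|$ is at most the trace norm. So is the square of the Hilbert-Schmidt norm, since $\|D_{[-1,1]}\|\leq1$.
\end{proof}

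\begin{proof}[Proof of Corollary \ref{cor:coupling}]
Restricted to $[-1,1]$, the two ensembles are determinantal processes whose kernels $A,B$ are positive contractions on $L^2([-1,1],d\mu)$ with $A-B=D_{[-1,1]}$. We use the following theorem (see \cite[Section 3.7]{lyons}): if $0\leq A'\leq A''\leq1$ are trace class, the process of $A'$ is stochastically dominated by that of $A''$. They can then be coupled so that the first is contained in the second, and the expected size of the difference is $\Tr(A''-A')$.

Let $\Pi$ be the projection onto the sum of the ranges of $A$ and $B$, which has finite rank. For an integer $q\geq3$ put $\eps=1/q$ and
\[
A_j=(1-2\eps)\big(A-j\eps D_{[-1,1]}\big)+\eps\Pi,\qquad0\leq j\leq q.
\]
Then $0\leq A_j\leq1-\eps$. Both $A_j$ and $A_{j+1}$ lie below the contraction $A_j+(1-2\eps)\eps(D_{[-1,1]})_-$. Their processes can thus be coupled with expected symmetric difference at most $\eps\|D_{[-1,1]}\|_1$. Both $A$ and $A_0$ lie above $(1-2\eps)A$, so their processes can be coupled at cost at most $3\eps\Tr\Pi$. The same holds for $B$ and $A_q$. Glue these couplings, take $q\geq6\Tr\Pi$, and apply \eqref{eq:stab}.
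\end{proof}

\section{Proof of Theorem \ref{thm:limits}}

Let $\sigma_{n,x}$ and $F_{n,x}$ be the objects \eqref{eq:notation} for the measure $\nu_{n,x}$ and the degree $n$. They do not depend on $c_n$, and they make sense for all real $x$. We have
\begin{equation}\label{eq:G}
F_{n,x}(z)=G_n\Big(x+\frac zn\Big),\qquad G_n(z)=\frac1n\int\frac{dZ_n(t)}{t-z}.
\end{equation}
The weak type inequality for the Hilbert transform gives $|\{x:|F_{n,x}(i)|>\lambda\}|\leq C/\lambda$. Analytic functions on $\bbC_+$ with $\Ima F\geq0$ and $|F(i)|\leq\lambda$ form a compact set, so the $F_{n,x}$ are tight. By Fubini's theorem,
\begin{equation}\label{eq:intensity}
\bbE\,\sigma_{n,x}([-a,a])\leq2a/|I|,
\end{equation}
so the $\sigma_{n,x}$ are tight as well.

Assume the hypothesis of (i). Pass to a subsequence and apply Skorokhod's representation theorem. We obtain random points $x_n$, each uniform in $I$, such that almost surely
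\begin{equation}\label{eq:skor}
(x_n,\nu_n,\cK_n,F_n):=(x_n,\nu_{n,x_n},\cK_{n,x_n},F_{n,x_n})\longrightarrow(x,\nu,\cK,F).
\end{equation}
In this section $k_n(z)=\cK_n(z,\overline z)^{1/2}$, $k(z)=\cK(z,\overline z)^{1/2}$ and $d\sigma=k^2d\nu$. Also, $Z$ is the measure in the Herglotz representation of $F$. Then $\sigma_{n,x_n}\to\sigma$ vaguely, and the rescaled zero counting measures converge vaguely to $Z$.

We first find the growth of $k$. The ergodic argument for $F$ is of the kind used by Aizenman and Warzel \cite{aw} for shift invariant Herglotz functions.

\begin{lemma}\label{lem:growth}
Almost surely on the event $\{\sigma\neq0\}$, there are $\rho>0$ and $\tau\in\bbR$ such that the following hold as $R\to\infty$, with $\Lambda(z)=\pi\rho|y|+\tau\Rea z$.

\emph{(a)} $F(Rz)\to-\tau+i\pi\rho$ locally uniformly in $\bbC_+$.

\emph{(b)} $R^{-1}\sigma(R\,\cdot)\to\rho\,dt$ vaguely.

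\emph{(c)} $R^{-1}\log k(Rz)\to\Lambda(z)$ in $L^1_{\rm loc}(\bbC)$, and $\log k(z)\leq\Lambda(z)+o(|z|)$ as $|z|\to\infty$.
\end{lemma}

\begin{proof}
Replacing $x$ by $x+t/n$ translates $(\sigma_{n,x},F_{n,x})$ by $t$, and changes the law of $x$ by $O(1/n)$ in total variation. Hence the law of $(\sigma,F)$ is invariant under translations. Let $\mathcal I$ be the $\sigma$-algebra of invariant events.

The function $h(z)=1/(F(z+i)+i)$ is analytic on $\overline{\bbC_+}$, with $|h|\leq1$ and $\Ima h<0$. By Birkhoff's theorem, its averages over $[0,R]$ and over $[-R,0]$ converge almost surely to $h_\infty=\bbE(h(0)\mid\mathcal I)$, and $\Ima h_\infty<0$. So $h(Rt)\to h_\infty$ weak-$*$ in $L^\infty(\bbR)$. By the Poisson formula, $h(Rz)\to h_\infty$ locally uniformly in $\bbC_+$. Since $h_\infty\neq0$, this gives (a) with some $\rho\geq0$.

The measure of the Herglotz function $F(Rz)$ is $R^{-1}Z(R\,\cdot)$, which therefore tends to $\rho\,dt$. Lemma \ref{lem:basic}(c) passes to the limit \eqref{eq:skor}, and (b) follows. By Birkhoff's theorem and \eqref{eq:intensity}, $\rho=\bbE(\sigma([0,1))\mid\mathcal I)$. Hence $\sigma=0$ almost surely on $\{\rho=0\}$.

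Lemma \ref{lem:basic}(b) passes to the limit in the form $|\partial_zk^2+Fk^2|\leq k^2/y$. By Gronwall's inequality, $k$ is either positive or identically zero in $\bbC_+$. In the second case $k\equiv0$ on $\bbR$ and $\sigma=0$. In the first, integrating the inequality along a segment gives
\[
\log k(Rz)=-\Rea\int_i^{Rz}F(\zeta)\,d\zeta+O(\log R)=R\Lambda(z)+o(R),
\]
locally uniformly for $z\in\bbC_+$. Since $k$ is symmetric and nondecreasing in $|y|$, the upper bound in (c) follows. The compactness property quoted in Section 2 then gives convergence in $L^1_{\rm loc}$.
\end{proof}

Lemma \ref{lem:approx} approximates $f$ by polynomials together with finitely many extra vectors. The next lemma is a mass transport argument, which shows that these extra vectors cannot be seen from a typical point.

For positive integers $a,q,R$ and $s\in[-R,R]$, put $d=\lceil R/q\rceil$. Let $\Pi_{n,s}$ be the orthogonal projection in $L^2(d\nu_n)$ onto the span of $\{e_\zeta:\zeta\in\Xi(s,8R,d)\}$, and let
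\[
Y_n(a,q,R)=\frac1{2R}\int_{-R}^R\Tr\big(1_{[-a,a]}\Pi_{n,s}\big)\,ds .
\]

\begin{lemma}\label{lem:transport}
Almost surely, for every $a$,
\begin{equation}\label{eq:transport}
\inf_{q}\ \liminf_{R\to\infty}\ \liminf_{n\to\infty}Y_n(a,q,R)=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $n,q,R$ and return to the original variable. Then $\Pi_{n,s}$ becomes a projection in $L^2(d\mu_n)$ which depends on $x_n$ and $s$ only through $x'=x_n+s/n$. Let $m_{x'}(E)$ be its trace against $1_E$. This is a measure of total mass at most $2d$. By Fubini's theorem,
\begin{align*}
\bbE\,Y_n&=\frac n{2R|I|}\int_I\int_{|x'-x|\leq R/n}m_{x'}\Big(\Big[x-\frac an,x+\frac an\Big]\Big)\,dx'\,dx\\
&\leq\frac n{2R|I|}\Big(|I|+\frac{2R}n\Big)\cdot\frac{2a}n\cdot2d .
\end{align*}
By Fatou's lemma, the iterated lower limit in \eqref{eq:transport} has expectation at most $2a/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
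(i) Fix a realization with $\sigma\neq0$ for which \eqref{eq:skor} and the conclusions of both lemmas hold. Lemma \ref{lem:growth}(b) gives \eqref{eq:rho}.

Let $P_n$ be the projection onto $\cP_n$ in $L^2(d\nu_n)$. For $g\in C_c(\bbR)$, the polynomials $P_ng$ converge locally uniformly to $\sK g(z)=\int\cK(z,t)g(t)\,d\nu(t)$. Hence
\[
\langle g,P_ng\rangle_{\nu_n}\to\langle g,\sK g\rangle_\nu,\qquad|\sK g(z)|\leq k(z)\|g\|_\nu .
\]
So $\sK$ extends to an operator on $L^2(d\nu)$ with $0\leq\sK\leq1$, and $\|\cK(z,\cdot)\|_\nu\leq k(z)$. By density, for every $g\in L^2(d\nu)$ the same integral defines an entire function which represents $\sK g$ and is bounded by $k\|g\|_\nu$. By Lemma \ref{lem:growth}(c), the range of $\sK$ lies in $\PW(\nu;\rho,\tau)$. To see that $\sK$ is the projection onto this space, it remains to prove that
\begin{equation}\label{eq:goal}
\langle f,(1-\sK)f\rangle_\nu=0\qquad\text{for all }f\in\PW(\nu;\rho,\tau).
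\end{equation}

Suppose instead that $\|f\|_\nu=1$ and the left side equals $\delta\in(0,1]$. Put $\eta=\delta/10$. Choose an integer $a$ and a continuous $\chi$, with $0\leq\chi\leq1_{[-a,a]}$, such that $g=\chi f$ satisfies $\|f-g\|_\nu<\eta$. Then
\begin{equation}\label{eq:defect}
\lim_{n\to\infty}\|P_n^\perp g\|_{\nu_n}^2=\langle g,(1-\sK)g\rangle_\nu\geq\delta-2\eta .
\end{equation}

Let $\Phi_{n,R}$ be the function \eqref{eq:Phi} built from $f$, the measure $\nu_n$ and the disk $\{|z|<20R\}$. For fixed $R$ and large $n$ we have $\|f1_{(-20R,20R)}\|_{\nu_n}\leq2$. So, by \eqref{eq:Phibound},
\begin{equation}\label{eq:logPhi}
\log^+\|\Phi_{n,R}\|\leq\log^+(|f|/k_n)+\log^+(3/|y|).
\end{equation}
By the compactness property, $\log k_n\to\log k$ in $L^1_{\rm loc}$. By the growth condition on $f$ and Lemma \ref{lem:growth}(c),
\[
R^{-2}\int_{|z|<20R}\log^+(|f|/k)\,dA=o(R).
\]
The left side of \eqref{eq:logPhi} is subharmonic. Averaging it over disks of radius $R$, we get
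\begin{equation}\label{eq:smalltype}
\limsup_{n\to\infty}\ \max_{B(0,9R)}\log^+\|\Phi_{n,R}\|=o(R).
\end{equation}

Fix $q$. For $|s|\leq R$, apply Lemma \ref{lem:approx} to $B(s,8R)$ with $d=\lceil R/q\rceil$. By \eqref{eq:smalltype},
\[
\limsup_{n\to\infty}\sup_{|s|\leq R}\|(P_n^\perp-\Pi_{n,s})(\phi_0f)\|_{\nu_n}\leq2^{1-R/q}\big(2+8Re^{o(R)}\big),
\]
which tends to zero as $R\to\infty$. If $R\geq a$, then \eqref{eq:filter} gives
\[
|\phi_0f-g|\leq|f-g|1_{[-9R,9R]}+2^{-d}|g|.
\]
So for every large $R$, all large $n$ and all $|s|\leq R$, we have $\|(P_n^\perp-\Pi_{n,s})g\|_{\nu_n}\leq2\eta$. Since $\Pi_{n,s}\leq P_n^\perp$, \eqref{eq:defect} then gives, for large $n$,
\[
\|\Pi_{n,s}g\|_{\nu_n}^2\geq\|P_n^\perp g\|_{\nu_n}^2-4\eta^2\geq\delta/2 .
\]
But $g$ is supported in $[-a,a]$ and $\|g\|^2_{\nu_n}\leq2$ for large $n$. Hence $\Tr(1_{[-a,a]}\Pi_{n,s})\geq\delta/4$, and so $Y_n(a,q,R)\geq\delta/4$. As $q$ was arbitrary, this contradicts \eqref{eq:transport}. This proves \eqref{eq:goal}.

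Suppose $\nu$ grows polynomially and $\tau\neq0$. Then $k(t)\leq e^{\tau t+o(|t|)}$ makes $\sigma$ finite on a half-line, contrary to Lemma \ref{lem:growth}(b). Finally, suppose $\nu$ is nondiscrete. For $f\in\PW(\nu;\rho,\tau)$, the entire functions $f$ and $\sK f$ agree on $\supp\nu$ and hence everywhere. Also $\cK(z,\cdot)\in\PW(\nu;\rho,\tau)$, since $|\cK(z,\zeta)|\leq k(z)k(\zeta)$. So $\cK$ is the reproducing kernel.

(ii) Let $\beta_{n,x}=\cK_{n,x}(i,-i)$ and $\widehat\cK_{n,x}=\cK_{n,x}/\beta_{n,x}$. By Lemma \ref{lem:basic}(b), a bound on $|F_{n,x}(i)|$ gives locally uniform bounds on $\widehat\cK_{n,x}(z,\overline z)$ in $\bbC_+$. By Lemma \ref{lem:basic}(a) and the Cauchy-Schwarz inequality, it gives locally uniform bounds on $\widehat\cK_{n,x}$ in $\bbC^2$. So the $\widehat\cK_{n,x}$ are tight, and it suffices to show that the $\beta_{n,x}$ are tight.

Take any subsequence along which $(\nu_{n,x},\sigma_{n,x},\widehat\cK_{n,x},\beta_{n,x})\Rightarrow(\nu,\sigma,\widehat\cK,\beta)$, where $\beta\in[0,\infty]$. We have $\widehat\cK_{n,x}(t,t)d\nu_{n,x}=d\sigma_{n,x}/\beta_{n,x}$. So, almost surely on $\{\beta=\infty\}$, the entire function $\widehat\cK(t,t)$ vanishes on $\supp\nu$, and hence identically. By Cauchy-Schwarz, $\widehat\cK$ then vanishes on $\bbR^2$, and so on $\bbC^2$. This contradicts $\widehat\cK(i,-i)=1$. Therefore $\beta<\infty$ almost surely.
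\end{proof}

\section{Proof of Theorem \ref{thm:tempered}}

\begin{proof}[Proof of Theorem \ref{thm:tempered}]
We have $\nu_{n,x}([-s,s])\leq\Theta_n(x)s^\gamma$ for $s\geq1$, so $\nu$ almost surely has polynomial growth. If $\mu_n$ is a fixed tempered measure, then for rational $t$ and integer $j\geq1$,
\[
\nu_{n,x}\big([t-1/j,t+1/j]\big)\geq\big(j(1+|t|)\big)^{-\gamma}\,\Theta_{jn}(x+t/n)^{-1}
\]
whenever $\Theta_n(x)<\infty$. The mass of a compact set is upper semicontinuous in the vague topology, so $\supp\nu=\bbR$ almost surely. In all cases, then, Theorem \ref{thm:limits}(ii) applies and the kernels are tight. It suffices to show that every subsequential limit $(x,\nu,\cK)$ satisfies $\cK=\cK^{\nu,\rho_\kappa(x)}$ almost surely. We realize such a limit as in \eqref{eq:skor}.

We first show that $\sigma\neq0$ almost surely. Let $b\geq1$ bound the diameter of the union of $I$ and all the supports. Fix an integer $p>\gamma/2$, and let $m$ be the largest odd integer not exceeding $n/p$. For $x\in I$, the function
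\[
g(t)=\Big(\frac{\sin(m\arcsin u)}{mu}\Big)^p,\qquad u=\frac{t-x}b,
\]
is a polynomial of degree less than $n$. It satisfies $|g(t)|\leq C(1+n|t-x|)^{-p}$ on $\supp\mu_n$, and $|g(t)|\geq(2/\pi)^p$ for $|t-x|\leq1/n$. Summing over dyadic ranges of $n|t-x|$ gives $\int g^2d\mu_n\leq C\Theta_n(x)c_n(x)$, where $C$ depends only on $b$, $p$ and $\gamma$. Since $K_n(\mu_n;t,t)\geq g(t)^2/\int g^2d\mu_n$, we obtain
\[
\sigma_{n,x}([-1,1])\geq\frac1{C\Theta_n(x)} .
\]
Thus $\sigma\neq0$ almost surely. By the proof of Theorem \ref{thm:limits}(i), $\tau=0$ and $\cK=\cK^{\nu,\rho}$, where $\rho>0$ is the random number in Lemma \ref{lem:growth}.

It remains to show that $\rho=\rho_\kappa(x)$. We use the exponential representation of Herglotz functions, as in the theory of reflectionless measures. By Lemma \ref{lem:growth}(a), $F(iR)\to i\pi\rho$. Hence there are nonrandom $R_n\to\infty$, with $R_n/n\to0$, such that $F_n(iR_n)\to i\pi\rho$ in probability. With $G_n$ as in \eqref{eq:G}, put
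\[
h_n(z)=\log\big(-iG_n(z+iR_n/n)\big),\qquad z\in\overline{\bbC_+},
\]
where $|\Ima h_n|<\pi/2$. Then
\begin{equation}\label{eq:hn}
h_n(x_n)\to\log(\pi\rho)\quad\text{in probability.}
\end{equation}
The limit is real and $x_n$ is uniform in $I$, so $\Ima h_n\to0$ in $L^2(I)$. Write $h_n=h_n^{(1)}+h_n^{(2)}$, where
\[
h_n^{(1)}(z)=\frac1\pi\int_I\frac{\Ima h_n(t)}{t-z}\,dt .
\]
Then $h_n^{(1)}\to0$ pointwise in $\bbC_+$, and its boundary values tend to zero in $L^2(\bbR)$. The imaginary part of $h_n^{(2)}$ is the Poisson integral of $1_{\bbR\setminus I}\Ima h_n$. So $h_n^{(2)}$ extends by reflection to $(\bbC\setminus\bbR)\cup I$, is real on $I$, and satisfies $|\Ima h_n^{(2)}|\leq\pi/2$.

In $\bbC_+$ we have $h_n^{(2)}\to\log(-iG)$, where $G(z)=\int(t-z)^{-1}d\kappa(t)$. By Vitali's theorem, $h_n^{(2)}$ converges locally uniformly on $(\bbC\setminus\bbR)\cup I$. So $\log(-iG)$ continues analytically across $I$ and is real there. By Stieltjes inversion, $\kappa$ has a positive real analytic density $\rho_\kappa$ on $I$, and $G(t+i0)=i\pi\rho_\kappa(t)$. Moreover, $h_n\to\log(\pi\rho_\kappa)$ in measure on $I$. Since $x_n\to x\in I$ almost surely, comparison with \eqref{eq:hn} gives $\rho=\rho_\kappa(x)$. This proves \eqref{eq:univ}.

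Finally, suppose the $\mu_n$ are supported in $\overline I$. Then $\arg G(t+i0)$ equals $0$ to the left of $I$, $\pi/2$ on $I$, and $\pi$ to the right of $I$. This determines $G$ up to a positive factor, which is fixed by $\kappa(\bbR)=1$. The Stieltjes transform of the arcsine distribution on $I$ has the same argument, so $\kappa$ is that distribution.
\end{proof}

\end{document}
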